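# Existence theorems for Henselian schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Henselization of a scheme along a closed subscheme is an algebraic counterpart of the formal completion. Grothendieck proved two existence theorems for formal sheaves, one for proper schemes over a complete base and one for hyperplane sections. We treat both problems for Henselizations.

We attach monodromy groups to a Henselian coherent sheaf. On a proper scheme over a Noetherian Henselian pair of any characteristic, we prove that the sheaf is algebraizable exactly when its monodromy at its associated points is finite. Using harmonic maps, we then prove that *every* reflexive sheaf on the Henselization of a normal complex projective variety of dimension at least 3 along an ample divisor is algebraizable. We also determine the submanifolds of complex projective space along which all Henselian vector bundles are algebraizable.

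**Keywords:** Henselian schemes, existence theorems, Lefschetz theorems, monodromy

**MSC:** 14A20, 13J15, 14B20, 14F35

## 1 Introduction

The Henselization $X^h$ of a scheme $X$ along a closed subscheme $Z$ has the same points as $Z$. Its local functions are, roughly, the algebraic functions on $X$ which are single-valued along an open part of $Z$. A coherent sheaf $\mathcal F$ on $X$ pulls back to a coherent sheaf $\mathcal F^h$ on $X^h$, and sheaves of this form are called algebraizable. This paper concerns the existence problem of Henselian GAGA: which coherent sheaves on $X^h$ are algebraizable?

For the formal completion, Grothendieck answered this question when $X$ is proper over a complete ring [EGA, III, 5.1.4], and when $Z$ is a hyperplane section of a projective variety [SGA2, XII]. We consider the Henselian versions of both situations, the second over $\mathbf C$.

### 1.1 Results

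For a coherent sheaf $\mathcal G$ on $X^h$ and a point $x\in X$, we construct a local system $\mathbb L_x(\mathcal G)$. It lives on the preimage of $Z$ in a large finite cover of $\overline{\{x\}}$. If $\mathcal G$ is a vector bundle, the transition matrices of $\mathbb L_x(\mathcal G)$ are the branches at $x$ of the transition matrices of $\mathcal G$. Their products around loops form a finitely generated monodromy group. Over a Henselian base, finitely many of these groups decide algebraizability.

**Theorem 3.4.2** (Existence over a Henselian base). *Let $(A,I)$ be a Noetherian Henselian pair, $X$ a proper $A$-scheme, and $\mathcal G$ a coherent sheaf on the $I$-adic Henselization $X^h$. The following are equivalent:*

1. *$\mathcal G$ is algebraizable;*
2. *$\mathbb L_x(\mathcal G)$ is constant for every $x\in X$;*
3. *$\mathbb L_x(\mathcal G)$ has a finite monodromy group for every associated point $x$ of $\mathcal G$.*

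*If $A$ is an $\mathbf F_p$-algebra, they are also equivalent to:*

4. *for every associated point $x$ of $\mathcal G$, the local system $\mathbb L_x(\mathcal G)/\mathfrak m_x$ has a monodromy group whose elements have all their eigenvalues in $\overline{\mathbf F}_p$.*

For a vector bundle on an integral scheme, this is a condition on one finitely generated matrix group. The condition can fail in every characteristic (Example 4.6.2).

Our main theorem says that in the Lefschetz situation over $\mathbf C$ no condition on the monodromy is needed. Call a smooth connected closed subvariety $V\subset\mathbf P^N_{\mathbf C}$ **admissible** if $\pi_1^{\text{ét}}(V)=1$ and $\mathcal O_V(1)$ is not an $\ell$-th power in $\operatorname{Pic}(V)$ for any prime $\ell$. Linear subspaces of positive dimension are admissible.

**Theorem 4.5.1** (Henselian Lefschetz theorem). *Let $V\subset\mathbf P^N_{\mathbf C}$ be admissible of codimension $c$. Let $X$ be a normal projective variety with $\dim X\ge c+2$, let $f:X\to\mathbf P^N$ be finite, and let $X^h$ be the Henselization along $Z=f^{-1}(V)$. Then $\mathcal F\mapsto\mathcal F^h$ is an equivalence from reflexive coherent sheaves on $X$ to reflexive coherent sheaves on $X^h$.*

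No transversality is assumed, and $Z$ may be reducible and arbitrarily singular.

**Corollary 4.5.3** (Ample divisors). *Let $X$ be a normal complex projective variety of dimension at least $3$, and $X^h$ its Henselization along an ample effective Cartier divisor. Every reflexive coherent sheaf on $X^h$, and in particular every vector bundle, comes from a unique reflexive sheaf on $X$.*

We also obtain a cohomology comparison in degrees $0$ and $1$ in characteristic zero (Corollary 4.5.4). For $X=\mathbf P^N$ the hypotheses of Theorem 4.5.1 are necessary as well as sufficient.

**Corollary 4.6.1** (Tubular neighborhoods in projective space). *Let $V\subset\mathbf P^N_{\mathbf C}$ be a smooth connected closed subvariety with $0<\dim V<N$. Every vector bundle on the Henselization of $\mathbf P^N$ along $V$ is algebraizable if and only if $\dim V\ge2$ and $V$ is admissible.*

### 1.2 Motivation and history

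Henselizations were studied as algebraic tubular neighborhoods by Cox [Cox]. Kato [Ka] showed, over a valuation ring, that coherent subsheaves of algebraizable sheaves on a proper scheme are algebraizable. Devadas [De2] extended this to all Henselian pairs and proved cohomology comparison in characteristic $p$. She left the existence problem in characteristic $p$ open. These theorems start from a sheaf already known to be algebraic, whereas Theorem 3.4.2 describes the whole essential image of $(\cdot)^h$.

In characteristic zero, the further results known to us are negative. De Jong showed that $\mathrm H^1(\mathcal O)$ can be nonzero on an affine Henselian scheme [dJ1] and on the Henselian projective line [dJ2]. The second example gives a non-algebraizable bundle of rank two [De2, Example 4.4.1]. Gongyo, Kato and Uchiba [GKU] showed that the affine non-vanishing holds in great generality. Thus Theorem 4.5.1 is a global existence theorem in a setting where the usual affine vanishing theorem is false.

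This rules out the usual proof by twisting and lifting sections. The formal theorems of [SGA2] and [Fa] do not suffice either. They algebraize the completion of a Henselian bundle, but the resulting formal isomorphism need not be given by algebraic functions. In Example 4.6.2 it cannot be.

Several ideas in the proofs come from elsewhere. Normalization in a separably closed field is a tool of Gabber [Ga]; see also [BGH]. De Jong [dJ1] used loops in such a normalization to produce cohomology classes. Obstructions coming from the finiteness of the set of conjugates of an algebraic function appear in [Hu] for Nash functions and in [GKU]. Lemma 4.2.1 is a form of the results of Zuo [Zu] and Lasell–Ramachandran [LR] on a question of Nori [No]. The join construction of Section 4.4 is Deligne's; see [FL, §3]. Our contribution is to show that monodromy is the only obstruction to algebraization, and that it vanishes in the Lefschetz situation.

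### 1.3 Dependence on previous work

From [De1] and [De2] we use only the description of the h-étale site. The other substantial inputs are stated in Section 2. Section 3 is algebraic and works in all characteristics. Section 4 is transcendental, and we make no claim about its analogue in characteristic $p$.

## 2 Background and previous work

Throughout, $X$ is a Noetherian scheme and $i:Z\to X$ is a closed immersion. For an $X$-scheme $Y$ we put $Y_Z=Y\times_XZ$. Varieties are irreducible, and connected spaces are nonempty.

The h-étale site of $X^h$ is equivalent to $Z_{\text{ét}}$, and quasi-coherent Zariski sheaves on $X^h$ are sheaves on this site. For quasi-coherent $\mathcal F$ on $X$, the sheaf $\mathcal F^h$ becomes $i^{-1}\mathcal F_{\text{ét}}$. See [De1, Proposition 5.3.3, Theorem 5.3.5] and [De2, §2]. In particular, the stalk of $\mathcal O^h=i^{-1}\mathcal O_X$ at a geometric point $\bar z$ of $Z$ is the strict Henselization $\mathcal O_{X,\bar z}$.

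**Definition 2.1.** A **coherent sheaf** on $X^h$ is a finitely presented $\mathcal O^h$-module $\mathcal G$ on $Z_{\text{ét}}$. It is **reflexive** if its stalks are reflexive. Its set of **associated points** $\operatorname{Ass}(\mathcal G)\subset X$ consists of the images of the associated primes of the $\mathcal O_{X,\bar z}$-modules $\mathcal G_{\bar z}$, for all $\bar z$.

**Remark 2.2.** Coherent Zariski sheaves on $X^h$ form a full subcategory of this category, because such a sheaf is recovered by restricting its h-étale sheaf to Zariski opens. Our existence theorems therefore hold for both notions of coherent sheaf.

The functor $(\cdot)^h$ is exact, and commutes with colimits, tensor products and $\mathcal Hom$ of coherent sheaves. Presentation matrices spread out to étale neighborhoods. So every coherent $\mathcal G$ has a **chart**: a quasi-compact étale $X$-scheme $U$ with $U_Z\to Z$ surjective, and a coherent sheaf $\mathcal F$ on $U$ with $\mathcal G|_{U_Z}\simeq\mathcal F^h$. Morphisms spread out as well, so coherent sheaves form an abelian category.

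The Henselian property of the base will enter only through the following theorem.

**Theorem 2.3** ([Ga]; [SP, Tag 0GS2]). *Let $(A,I)$ be a Henselian pair and $Y$ a proper $A$-scheme. Restriction is an equivalence between finite étale schemes over $Y$ and over $Y\otimes_AA/I$. In particular, $Y\otimes_AA/I$ is connected if $Y$ is.*

The remaining results are used in Section 4. For a complex variety, $\pi_1$ denotes the topological fundamental group.

**Theorem 2.4.** *Let $\phi:T\to\mathbf P^n$ be a morphism from a complex variety, with image of dimension $d$.*

1. *If $T$ is smooth, $d\ge2$, and $H$ is a general hyperplane, then $\phi^{-1}(H)$ is smooth and connected, and $\pi_1(\phi^{-1}(H))\to\pi_1(T)$ is surjective.*
2. *If $T$ is complete and $V\subset\mathbf P^n$ is a closed subvariety of codimension less than $d$, then $\phi^{-1}(V)$ is connected. If moreover $T$ is smooth and $V$ is linear, then $\pi_1(\phi^{-1}(V))\to\pi_1(T)$ is surjective.*
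3. *Suppose that $T$ is smooth and $\phi$ is quasi-finite. Let $\Lambda$ be any linear subspace of codimension at most $d-2$, and $\Lambda_\delta$ its $\delta$-neighborhood in the Fubini–Study metric. For small $\delta$, the space $\phi^{-1}(\Lambda_\delta)$ is connected and $\pi_1(\phi^{-1}(\Lambda_\delta))\to\pi_1(T)$ is bijective.*

Parts (1) and (2) are in [FL, §§1–3]. Part (3) is a case of [GM, Part II, §1.2]. We also use the standard facts that the smooth locus of a connected normal analytic space is connected, and that the fundamental group of a dense Zariski open subset of a normal variety surjects onto that of the variety.

**Theorem 2.5.** *Let $T$ be a smooth complex projective variety with universal cover $\widetilde T$. Let $k$ be $\mathbf C$ or a finite extension of $\mathbf Q_p$. Let $G$ be a split simple adjoint $k$-group, with symmetric space or Bruhat–Tits building $\mathfrak B$. For every Zariski dense representation $\pi_1(T)\to G(k)$, there is a continuous equivariant map $u:\widetilde T\to\mathfrak B$ such that $\operatorname{dist}(u(\cdot),b)^2$ is plurisubharmonic for all $b\in\mathfrak B$.*

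Here $u$ is the pluriharmonic map of [Cor] and [Sa] for $k=\mathbf C$, and of [GS, §7] and [Ey, §3] otherwise. Its restriction to any holomorphic disc is harmonic, so it pulls convex functions back to plurisubharmonic functions.

**Lemma 2.6** ([BG, Lemma 2.1]). *Given an infinite subset of a finitely generated integral domain, there is an embedding of the domain into a local field under which the subset is unbounded.*

## 3 Monodromy and algebraization

### 3.1 Overview

We prove Theorem 3.4.2 in three steps. The first two apply to an arbitrary pair $(X,Z)$ and are used again in Section 4.

(I) In Section 3.2 we construct the local system $\mathbb L_x(\mathcal G)$ on a space $\Delta_x$.

(II) In Section 3.3 we show that $\mathcal G$ embeds in an algebraizable sheaf if these local systems are constant. We also show that subsheaves can be algebraized where the spaces $\Delta_x$ are connected.

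(III) In Section 3.4 we show that, for $X$ proper over a Henselian pair, $\Delta_x$ is connected and finite monodromy implies constancy.

### 3.2 The local systems of a coherent sheaf

Fix $x\in X$ and a separable closure $\bar\kappa$ of its residue field. Let $\bar x:\operatorname{Spec}\bar\kappa\to X$ be the resulting geometric point, and let $(R_x,\mathfrak m_x)$ be the strict Henselization of $X$ there. Let $\nu:X_x^+\to X$ be the normalization of $\overline{\{x\}}$ in $\bar\kappa$. Put
$$\Delta_x=(X_x^+)_Z,\qquad \pi_x:\Delta_x\to Z .$$

The scheme $X_x^+$ is normal with separably closed function field, so its local rings are strictly Henselian (see [Ga, Lemma 3]). The same then holds for $\Delta_x$. On these two schemes étale maps are local isomorphisms, and we identify étale sheaves with Zariski sheaves.

Let $M$ be an $R_x$-module. Since $X_x^+$ is irreducible, the direct image of $M$ from its generic point is the constant sheaf $\underline M$. Thus $\bar x_*M=\nu_*\underline M$ on $X_{\text{ét}}$. Direct image along an integral morphism is exact and commutes with base change [SGA4, VIII, 5.6]. Hence $\pi_{x*}$ is exact, and
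$$i^{-1}\bar x_*M=\pi_{x*}\underline M. \tag{$*$}$$
In particular, the ring map $\mathcal O_X\to\bar x_*R_x$ gives a ring map $\pi_x^{-1}\mathcal O^h\to\underline{R_x}$.

**Definition 3.2.1.** For a coherent sheaf $\mathcal G$ on $X^h$, put
$$\mathbb L_x(\mathcal G)=\pi_x^{-1}\mathcal G\otimes_{\pi_x^{-1}\mathcal O^h}\underline{R_x},\qquad \mathbb L_{x,n}(\mathcal G)=\mathbb L_x(\mathcal G)/\mathfrak m_x^n\mathbb L_x(\mathcal G).$$
Let $\alpha_{x,n}:\mathcal G\to\pi_{x*}\mathbb L_{x,n}(\mathcal G)$ be the adjunction map.

By a **local system** we mean a locally constant sheaf of finitely generated modules.

**Lemma 3.2.2.**

1. *$\mathbb L_x(\mathcal G)$ is a local system of $R_x$-modules on $\Delta_x$.*
2. *For $\mathcal F$ coherent on $X$, the local system $\mathbb L_x(\mathcal F^h)$ is constant with value $\mathcal F_{\bar x}$. The map $\alpha_{x,n}$ is then obtained by applying $i^{-1}$ to $\mathcal F\to\bar x_*(\mathcal F_{\bar x}/\mathfrak m_x^n\mathcal F_{\bar x})$.*
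3. *If $\mathfrak m_x^nM=0$, then $\bar x_*M$ is quasi-coherent.*
4. *Put $\mathcal R_{x,n}=\bar x_*(R_x/\mathfrak m_x^n)$. Then $\alpha_{x,n}$ is identified with the natural map $\mathcal G\to\mathcal G\otimes\mathcal R_{x,n}^h$.*

*Proof.* (1) Locally, $\mathbb L_x(\mathcal G)$ is the cokernel of a finite matrix of sections of $\underline{R_x}$. Such a matrix is locally constant.

(2) For the same reason, $\nu^{-1}\mathcal F\otimes\underline{R_x}$ is a local system on $X_x^+$. That space is irreducible, so the local system is constant, with value its generic stalk $\mathcal F_{\bar x}$. Now restrict to $\Delta_x$ and use $(*)$.

(3) Let $a:\operatorname{Spec}(R_x/\mathfrak m_x^n)\to X$ be the natural map. Every étale scheme over its source is a disjoint union of copies of the source. So $\bar x_*M$ is the étale sheaf of the quasi-coherent module $a_*\widetilde M$.

(4) By $(*)$ there is a natural map $\mathcal G\otimes\mathcal R_{x,n}^h\to\pi_{x*}\mathbb L_{x,n}(\mathcal G)$, which is an isomorphism for $\mathcal G=\mathcal O^h$. Both sides are right exact in $\mathcal G$ and commute with étale localization. Local presentations of $\mathcal G$ give the result. ∎

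### 3.3 Reduction to the associated points

The aim of this section is the following statement.

**Proposition 3.3.1.** *Let $\mathcal G$ be a coherent sheaf on $X^h$.*

1. *If $\mathbb L_{x,n}(\mathcal G)$ is constant for all $x\in\operatorname{Ass}(\mathcal G)$ and all $n$, then $\mathcal G$ embeds in $\mathcal F^h$ for some coherent $\mathcal F$ on $X$.*
2. *Suppose $\mathcal G\subset\mathcal F^h$ with $\mathcal F$ coherent. Let $\Sigma\subset X$ be the closure of the set of $x\in\operatorname{Ass}(\mathcal F^h/\mathcal G)$ for which $\Delta_x$ is not connected. Then there is a coherent $\mathcal F_1\subset\mathcal F$ such that $\mathcal G\subset\mathcal F_1^h$, and $\mathcal F_1^h/\mathcal G$ is killed by a power of the ideal of $\Sigma$.*

We first prove a form of primary decomposition.

**Lemma 3.3.2.** *The set $\operatorname{Ass}(\mathcal G)$ is finite, and for large $n$ the map*
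$$(\alpha_{x,n})_x:\ \mathcal G\longrightarrow\bigoplus_{x\in\operatorname{Ass}(\mathcal G)}\pi_{x*}\mathbb L_{x,n}(\mathcal G)$$
*is injective.*

*Proof.* Choose a chart $(U,\mathcal F)$. If the closure of an associated point of $\mathcal F$ misses $U_Z$, remove that closure from $U$. After this, every associated point of $\mathcal F$ specializes into $U_Z$. Strict Henselization is faithfully flat with zero-dimensional fibers. Therefore $\operatorname{Ass}(\mathcal G)$ is the image of the finite set $\operatorname{Ass}(\mathcal F)$.

By Lemma 3.2.2(4) and exactness of $(\cdot)^h$, it suffices to show that
$$\mathcal K=\ker\Big(\mathcal F\to\bigoplus_{x\in\operatorname{Ass}(\mathcal G)}\mathcal F\otimes\mathcal R_{x,n}|_U\Big)$$
vanishes for large $n$. Let $u\in\operatorname{Ass}(\mathcal F)$ have image $x$. The algebra $\mathcal R_{x,n}|_U$ has the direct image of $\mathcal O_{U,u}^{\rm sh}/\mathfrak m_u^n\mathcal O_{U,u}^{\rm sh}$ as a factor. Faithful flatness gives $\mathcal K_u\subset\mathfrak m_u^n\mathcal F_u$.

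The $\mathfrak m_u$-power torsion of $\mathcal F_u$ has finite length, so it meets $\mathfrak m_u^n\mathcal F_u$ trivially for large $n$. Thus for large $n$ no associated point of $\mathcal F$ is associated to its subsheaf $\mathcal K$. Hence $\mathcal K=0$. ∎

*Proof of Proposition 3.3.1.* (1) Take $n$ as in Lemma 3.3.2 and write $\mathbb L_{x,n}(\mathcal G)\simeq\underline{M_x}$. By $(*)$, the sheaf $\mathcal G$ embeds in $\mathcal Q^h$, where $\mathcal Q=\bigoplus_x\bar x_*M_x$. By Lemma 3.2.2(3), $\mathcal Q$ is quasi-coherent, so it is the filtered union of its coherent subsheaves $\mathcal F$. Since $\mathcal G$ is of finite type and $Z$ is quasi-compact, $\mathcal G$ lies in some $\mathcal F^h$.

(2) Put $\mathcal H=\mathcal F^h/\mathcal G$, and take $n$ as in Lemma 3.3.2 for $\mathcal H$. Let $x\in\operatorname{Ass}(\mathcal H)$ have $\Delta_x$ connected, and put $M=\mathcal F_{\bar x}/\mathfrak m_x^n\mathcal F_{\bar x}$.

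We have a surjection of local systems $\underline M\to\mathbb L_{x,n}(\mathcal H)$. Its kernel at a point of $\Delta_x$ is a submodule of $M$ which depends locally constantly on the point. By connectedness it is a fixed submodule $M'$. By Lemma 3.2.2(2), the composite
$$\mathcal F^h\to\mathcal H\to\pi_{x*}\mathbb L_{x,n}(\mathcal H)$$
is therefore the Henselization of a map $\mathcal F\to\bar x_*(M/M')$ of quasi-coherent sheaves.

Let $\mathcal F_1$ be the intersection of the kernels of these maps, for all such $x$. Then $\mathcal G\subset\mathcal F_1^h$. By Lemma 3.3.2, $\mathcal F_1^h/\mathcal G$ embeds in the sum of the sheaves $\pi_{x*}\mathbb L_{x,n}(\mathcal H)$ over the remaining $x\in\operatorname{Ass}(\mathcal H)$. The $n$-th power of the ideal of $\Sigma$ kills this sum. ∎

### 3.4 Proper schemes over a Henselian pair

A **finite model** at $x$ is an integral scheme $Y$, finite over $X$, with a dominant $X$-morphism $X_x^+\to Y$. By Lemma A.1, every local system $\mathbb L$ on $\Delta_x$ is the pullback of a Zariski local system $\mathbb L_Y$ on $Y_Z$ for some finite model $Y$.

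In this section $X$ is proper over a Noetherian Henselian pair $(A,I)$, and $Z$ is defined by $I$. Every $Y_Z$ is then connected by Theorem 2.3.

**Definition 3.4.1.** A **monodromy group** of $\mathbb L$ is the monodromy group of some such $\mathbb L_Y$.

To compute it, cover the Noetherian space $Y_Z$ by finitely many connected opens on which $\mathbb L_Y$ is trivialized. There is one transition map for each connected component of each overlap. The monodromy group consists of the products of these maps along closed chains based at one of the opens. It is a quotient of the fundamental group of a finite graph, so it is finitely generated. Passing to a larger model replaces it by a subgroup, up to conjugacy.

**Theorem 3.4.2** (Existence over a Henselian base). *For a coherent sheaf $\mathcal G$ on $X^h$, the following are equivalent:*

1. *$\mathcal G$ is algebraizable;*
2. *$\mathbb L_x(\mathcal G)$ is constant for every $x\in X$;*
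3. *$\mathbb L_x(\mathcal G)$ has a finite monodromy group for every $x\in\operatorname{Ass}(\mathcal G)$.*

*If $A$ is an $\mathbf F_p$-algebra, they are also equivalent to:*

4. *for every $x\in\operatorname{Ass}(\mathcal G)$, the local system $\mathbb L_{x,1}(\mathcal G)$ has a monodromy group whose elements have all their eigenvalues in $\overline{\mathbf F}_p$.*

*Proof.* Lemma 3.2.2(2) shows that (1) implies (2). Clearly (2) implies (3) and (4).

Assume (3) or (4), and fix $x\in\operatorname{Ass}(\mathcal G)$ and $n\ge1$. We claim that $\mathbb L_{x,n}(\mathcal G)$ has a finite monodromy group. This is immediate under (3).

Under (4), Lemma A.1 gives a monodromy group $\Gamma$ of $\mathbb L_{x,n}(\mathcal G)$ whose reduction modulo $\mathfrak m_x$ has eigenvalues in $\overline{\mathbf F}_p$. Each element of $\Gamma$ has a power which is unipotent modulo $\mathfrak m_x$. That power is unipotent, hence of $p$-power order. So $\Gamma$ is a finitely generated torsion group. It is linear over a coefficient field of the Artinian ring $R_x/\mathfrak m_x^n$, and is therefore finite by the Burnside–Schur theorem. This proves the claim.

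Thus, for some finite model $Y$, a descent of $\mathbb L_{x,n}(\mathcal G)$ to $Y_Z$ becomes constant on a finite étale cover of $Y_Z$. By Theorem 2.3 this cover extends to a finite étale cover $Y'\to Y$. The map $X_x^+\to Y$ lifts to $Y'$, because $X_x^+$ is normal with separably closed function field. Hence $\mathbb L_{x,n}(\mathcal G)$ is constant.

Proposition 3.3.1(1) now embeds $\mathcal G$ in some $\mathcal F^h$. All the spaces $\Delta_x$ are connected by Lemma A.1. So $\Sigma=\emptyset$ in Proposition 3.3.1(2), and $\mathcal G=\mathcal F_1^h$. ∎

The last paragraph also reproves the Noetherian case of the subsheaf theorem of [De2]. The next proposition shows that there is no need to search through models when normalizations are finite, for example when $A$ is excellent.

**Proposition 3.4.3.** *If $\mathcal G$ is algebraizable, then every descent $\mathbb L_Y$ of $\mathbb L_x(\mathcal G)$ to a normal finite model $Y$ has finite monodromy.*

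*Proof.* By Lemma A.1, $\mathbb L_Y$ becomes constant on $Y'_Z$ for some finite model $Y'\to Y$. Since $Y$ is normal, going-down shows that $Y'\to Y$ is open. So $q:Y'_Z\to Y_Z$ is open and closed, with finite fibers.

A trivialization lifts $q$ to the covering space of $Y_Z$ which parametrizes trivializations of the stalks of $\mathbb L_Y$. The image of this lift is open and closed, and has finite fibers. The monodromy group acts freely on such a fiber, so it is finite. ∎

## 4 Algebraization along subvarieties of projective space

### 4.1 Overview

We now work over $\mathbf C$, except in Example 4.6.2. A Zariski local system on a scheme of finite type gives a local system in the classical topology. One is constant if and only if the other is, since Zariski connected opens are classically connected.

The property we exploit is that *a Zariski local system is constant on every irreducible closed subset*. The proof of Theorem 4.5.1 runs as follows.

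(I) In Section 4.2 we use this property to force finite monodromy on a smooth projective variety.

(II) In Section 4.3 we treat a Zariski local system on a linear section of a normal variety. We extend it to a Zariski neighborhood, and find a smooth projective variety mapping into that neighborhood to which (I) applies.

(III) In Section 4.4 we reduce from an admissible subvariety to a linear subspace, and kill the finite monodromy by a finite cover.

(IV) In Section 4.5 we apply this to the finite models of $X$ and conclude by Proposition 3.3.1.

Singular varieties are unavoidable even if $X$ is smooth, since we have no control over its finite models.

### 4.2 Finiteness of monodromy

As noted in Section 1.2, the following lemma is essentially due to Zuo and Lasell–Ramachandran. We prove it in the form needed here, with no semisimplicity assumption.

**Lemma 4.2.1.** *Let $T$ be a smooth projective variety, and $D\subset T$ a connected Zariski closed subset with $\pi_1(D)\to\pi_1(T)$ surjective. Let $\mathbb M$ be a classical local system on $T$ over a field of characteristic zero. If $\mathbb M$ is constant on every irreducible component of $D$, then its monodromy group $\Gamma$ is finite.*

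*Proof.* Since $\Gamma$ is finitely generated, we may regard it as a subgroup of $\mathrm{GL}_r(\mathbf C)$. Let $T_\Gamma\to T$ be the covering with group $\Gamma$, and $D_\Gamma$ the preimage of $D$.

The set $D_\Gamma$ is $\Gamma$-stable. It is connected, by the surjectivity on $\pi_1$. It is a locally finite union of compact irreducible analytic sets, because the covering is trivial over each component of $D$. By the maximum principle, every continuous plurisubharmonic function on $T_\Gamma$ is constant on $D_\Gamma$.

Suppose that $\Gamma$ is infinite. The hypotheses pass to connected finite étale covers of $T$, so we may replace $\Gamma$ by subgroups of finite index. In particular we may assume that its Zariski closure is connected.

Suppose first that this closure is solvable. An infinite finitely generated solvable group has a subgroup of finite index which surjects onto $\mathbf Z$. So we may assume there is a surjection $\chi:\Gamma\to\mathbf Z$. By Hodge theory, $\chi$ is given by the periods of the real part of a holomorphic $1$-form on $T$. A primitive of this real form is a pluriharmonic function $u$ on $T_\Gamma$ with $u(\gamma t)=u(t)+\chi(\gamma)$. As $u$ is constant on $D_\Gamma$, we get $\chi=0$, a contradiction.

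Otherwise, the closure has a simple adjoint quotient $G$, which we realize as a split matrix group over $\mathbf Q$. The image of $\Gamma$ in $G$ is Zariski dense, hence infinite, and its matrix entries lie in a finitely generated domain. Lemma 2.6 gives a homomorphism $\Gamma\to G(k)$ with unbounded image, where $k$ is $\mathbf C$ or a finite extension of some $\mathbf Q_p$. The image is still Zariski dense, since it is obtained by an embedding of fields.

The map $u$ of Theorem 2.5 factors through $T_\Gamma$ by equivariance. Choose $t_0\in D_\Gamma$. The function $\operatorname{dist}(u(\cdot),u(t_0))^2$ is constant on $D_\Gamma$, hence zero there. So $\Gamma$ fixes $u(t_0)$. Point stabilizers in $G(k)$ are bounded, and we again have a contradiction. ∎

### 4.3 Linear sections

**Proposition 4.3.1.** *Let $J$ be a normal projective variety and $f:J\to\mathbf P^n$ a finite morphism. Let $\Lambda$ be a linear subspace of codimension $e\ge1$ with $\dim J\ge e+2$, and put $W=f^{-1}(\Lambda)$. Let $\mathbb L$ be a Zariski local system on $W$ over a field of characteristic zero.*

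*Then $\mathbb L$ extends to a classical local system $\mathbb M$ with finite monodromy on a Zariski open subset $\Omega\subset J$ which contains $W$ and the smooth locus $J_{\rm reg}$.*

*Proof.* If $W=J$, then $\mathbb L$ is constant, so assume $W\neq J$. By Theorem 2.4(2), $W$ is connected. Let $r$ be the rank of $\mathbb L$.

(a) *Extension.* The compact subpolyhedron $W$ is a retract of a classical neighborhood in $J$. So $\mathbb L$ extends to a local system $\mathbb L_\delta$ on $W_\delta=f^{-1}(\Lambda_\delta)$ for small $\delta$. By Theorem 2.4(3) for $J_{\rm reg}$, the restriction of $\mathbb L_\delta$ to $W_\delta\cap J_{\rm reg}$ extends to a local system $\mathbb M_0$ on $J_{\rm reg}$.

Let $j:J_{\rm reg}\to J$ be the inclusion. By normality, every connected classical open subset of $J$ meets $J_{\rm reg}$ in a connected set. This has two consequences. First, $j_*\mathbb M_0$ restricts to $\mathbb L_\delta$ on $W_\delta$. Second, the set $\Omega$ of points where $j_*\mathbb M_0$ has a stalk of dimension $r$ is classically open, and $\mathbb M=(j_*\mathbb M_0)|_\Omega$ is a local system.

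The sheaf $j_*\mathbb M_0$ is algebraically constructible, so $\Omega$ is a constructible set. Being classically open, it is Zariski open. It contains $W$ and $J_{\rm reg}$. Put $S=J\smallsetminus\Omega$, and let $\Gamma$ be the monodromy group of $\mathbb M$. We must show that $\Gamma$ is finite.

(b) *Reduction to codimension one.* Choose a projective resolution $\mu:\widetilde J\to J$ on which projection from $\Lambda$ becomes a morphism $g:\widetilde J\to\mathbf P^{e-1}$. Put
$$\phi=f\circ\mu,\qquad B=g(\widetilde J),\qquad \widetilde\Omega=\mu^{-1}(\Omega).$$
A point $b\in B$ corresponds to a linear space $\Lambda_b$ containing $\Lambda$ as a hyperplane, and $\phi(g^{-1}(b))\subset\Lambda_b$.

Choose a smooth dense open $B^\circ\subset B$ over which $g$ is smooth and every component of every fiber meets the locus where $\mu$ is an isomorphism. The image under $\phi$ of such a component has dimension $\dim J-\dim B\ge3$, so it meets $\Lambda$. Hence some irreducible component $E$ of $\phi^{-1}(\Lambda)$ dominates $B$. We have $E\subset\widetilde\Omega$. The pullback of $\mathbb M$ to $E$ is constant, since $\mu(E)$ is an irreducible closed subset of $W$.

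Let $\widetilde\Omega^\circ$ and $E^\circ$ be the parts of $\widetilde\Omega$ and $E$ over $B^\circ$. After shrinking $B^\circ$, both are topological fiber bundles over it [Ve, Corollaire 5.1]. Choose $y\in E^\circ$, put $b=g(y)$, and let $\Phi$ be the component of $g^{-1}(b)$ through $y$. There is an exact sequence
$$\pi_1(\Phi\cap\widetilde\Omega,y)\to\pi_1(\widetilde\Omega^\circ,y)\to\pi_1(B^\circ,b).$$

The middle group surjects onto $\Gamma$, because $\widetilde\Omega^\circ$ and the normal variety $\Omega$ share a dense Zariski open subset. The image of the first group in $\Gamma$ is a normal subgroup $\Gamma_1$. The fibers of $E^\circ\to B^\circ$ have finitely many components, so $\pi_1(E^\circ,y)$ has image of finite index in $\pi_1(B^\circ,b)$. But $\pi_1(E^\circ,y)$ maps trivially to $\Gamma$. It follows that $\Gamma/\Gamma_1$ is finite.

(c) *Reduction to a projective variety.* The closed subset $f(S)\cap\Lambda_b$ of $\Lambda_b$ misses the hyperplane $\Lambda$, so it is finite. A general hyperplane $H\subset\Lambda_b$ avoids it. Therefore the projective scheme $T=\Phi\cap\phi^{-1}(H)$ lies in $\widetilde\Omega$.

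By Theorem 2.4(1) for $\Phi\cap\widetilde\Omega\to\Lambda_b$, the scheme $T$ is a smooth variety and $\pi_1(T)$ surjects onto $\Gamma_1$. We have $\dim\phi(T)\ge2$, and $\Lambda\cap H$ is a hyperplane in $H$. By Theorem 2.4(2), the set $D=T\cap\phi^{-1}(\Lambda)$ is connected and $\pi_1(D)\to\pi_1(T)$ is surjective.

Each irreducible component of $D$ maps onto an irreducible closed subset of $W$, so $\mathbb M$ is constant on it. Lemma 4.2.1 shows that $\Gamma_1$ is finite. Hence so is $\Gamma$. ∎

### 4.4 Reduction of the admissible case

**Proposition 4.4.1.** *Let $V\subset\mathbf P^N$ be admissible of codimension $c$. Let $Y$ be a normal projective variety with $\dim Y\ge c+2$, and $f:Y\to\mathbf P^N$ a finite morphism. Let $\mathbb L$ be a Zariski local system on $f^{-1}(V)$ over a field of characteristic zero. Then there is a finite surjection $Y'\to Y$ from a normal variety such that $\mathbb L$ becomes constant on $f^{-1}(V)\times_YY'$.*

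*Proof.* Let $C_Y$ and $C_V$ be the complements of the zero sections in $f^*\mathcal O(-1)$ and $\mathcal O_V(-1)$.

We first show that $\pi_1(C_V)$ has no nontrivial finite quotient. Since $\pi_1^{\text{ét}}(V)=1$, every finite quotient is generated by the loop in a fiber of $C_V\to V$. If a nontrivial one existed, some class in $\mathrm H^1(C_V,\mathbf Z/\ell)$ would be nonzero on a fiber, for some prime $\ell$. By the Gysin sequence, $c_1(\mathcal O_V(1))$ would vanish in $\mathrm H^2(V,\mathbf Z/\ell)$. By the Kummer sequence, $\mathcal O_V(1)$ would be an $\ell$-th power, contrary to admissibility.

Now put $P=(C_Y\times C_V)/\mathbf G_m$, for the diagonal action. The projection $q:P\to Y$ is Zariski locally trivial with fiber $C_V$, so $P$ is a normal variety. It is finite over the open set
$$\{[v:w]\mid v,w\in\mathbf C^{N+1}\smallsetminus\{0\}\}\subset\mathbf P^{2N+1}.$$
Let $J$ be the normalization, in the function field of $P$, of the closure of the image of $P$. Then $J$ is finite over $\mathbf P^{2N+1}$, and $P\subset J$ is the preimage of the displayed open set.

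The linear space $\Lambda=\{v=w\}$ lies in that open set and has codimension $N+1$. Its preimage $W\subset P$ is mapped isomorphically onto $f^{-1}(V)$ by $q$. Moreover
$$\dim J=\dim Y+\dim V+1\ge(N+1)+2 .$$
By Proposition 4.3.1, $\mathbb L$ extends from $W$ to a local system $\mathbb M$ with finite monodromy on a Zariski open set $\Omega\supset W\cup q^{-1}(Y_{\rm reg})$.

By the first part of the proof, $\mathbb M$ is constant on the fibers of $q$ over $Y_{\rm reg}$. So its restriction to $q^{-1}(Y_{\rm reg})$ comes from a local system with finite monodromy on $Y_{\rm reg}$. Let $Y'$ be the normalization of $Y$ in a connected finite étale cover of $Y_{\rm reg}$ which trivializes this local system.

The scheme $(\Omega\cap P)\times_YY'$ is a normal variety, being open in a $C_V$-bundle over $Y'$. The pullback of $\mathbb M$ is constant on a dense Zariski open subset of it, and hence on all of it. Restricting to $W\times_YY'$ completes the proof. ∎

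### 4.5 Algebraization of reflexive sheaves

**Theorem 4.5.1** (Henselian Lefschetz theorem). *Let $V\subset\mathbf P^N_{\mathbf C}$ be admissible of codimension $c$. Let $X$ be a normal projective variety with $\dim X\ge c+2$, let $f:X\to\mathbf P^N$ be finite, and let $X^h$ be the Henselization along $Z=f^{-1}(V)$. Then $\mathcal F\mapsto\mathcal F^h$ is an equivalence from reflexive coherent sheaves on $X$ to reflexive coherent sheaves on $X^h$.*

The functor preserves reflexivity, by flatness. Note that a closed subset of $X$ disjoint from $Z$ has dimension less than $c$, and so has codimension at least $3$. We first prove the part of the theorem which does not need admissibility.

**Lemma 4.5.2.** *In the situation of Theorem 4.5.1, allow $V$ to be any closed subvariety of codimension $c$.*

1. *If $\mathcal F$ is reflexive on $X$, then every reflexive coherent subsheaf $\mathcal G\subset\mathcal F^h$ equals $\mathcal E^h$ for some reflexive $\mathcal E\subset\mathcal F$.*
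2. *The functor $(\cdot)^h$ is fully faithful on reflexive sheaves.*

*Proof.* (1) By Theorem 2.4(2) and Lemma A.1, $\Delta_x$ is connected whenever $\dim\overline{\{x\}}>c$. So the set $\Sigma$ of Proposition 3.3.1(2) has codimension at least $2$. Take $\mathcal F_1$ as in that proposition, and put $\mathcal E=\mathcal F_1^{\vee\vee}\subset\mathcal F$.

For each $\bar z$, the inclusion $\mathcal G_{\bar z}\subset\mathcal E_{\bar z}$ is an equality at all primes of height at most one of the normal domain $\mathcal O_{X,\bar z}$. Both modules are reflexive, so they are equal.

(2) A map of torsion-free sheaves on $X$ which vanishes on one stalk is zero. Since $Z\ne\emptyset$, the functor is faithful.

Let $\mathcal F$ and $\mathcal F'$ be reflexive, and let $\psi:\mathcal F^h\to(\mathcal F')^h$ be a morphism. By (1), its graph is $\mathcal E^h$ for a reflexive $\mathcal E\subset\mathcal F\oplus\mathcal F'$. The projection $\mathcal E\to\mathcal F$ is an isomorphism at all points of $Z$, hence outside a closed set of codimension at least $3$. By reflexivity it is an isomorphism. So $\mathcal E$ is the graph of a morphism whose Henselization is $\psi$. ∎

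*Proof of Theorem 4.5.1.* By Lemma 4.5.2(2), it remains to algebraize a reflexive sheaf $\mathcal G$ on $X^h$. Its only possible associated point is the generic point $\eta$ of $X$. The ring $R_\eta$ is an algebraic closure of $\mathbf C(X)$, so $\mathbb L_\eta(\mathcal G)$ is a local system over a field of characteristic zero.

By Lemma A.1, it descends to a Zariski local system on $Y_Z$ for some finite model $Y$ at $\eta$. We may take $Y$ normal. By Proposition 4.4.1, the descent becomes constant on $Y'_Z$ for a finite surjection $Y'\to Y$ of normal varieties. The map $X_\eta^+\to Y$ lifts to $Y'$, so $\mathbb L_\eta(\mathcal G)$ is constant.

By Proposition 3.3.1(1), $\mathcal G$ embeds in $\mathcal F^h$ for some coherent $\mathcal F$. Being torsion-free, it also embeds in $(\mathcal F^{\vee\vee})^h$. Lemma 4.5.2(1) now shows that $\mathcal G$ comes from a reflexive sheaf on $X$. ∎

**Corollary 4.5.3** (Ample divisors). *Let $X$ be a normal complex projective variety of dimension at least $3$, and $X^h$ its Henselization along an ample effective Cartier divisor. Every reflexive coherent sheaf on $X^h$, and in particular every vector bundle, comes from a unique reflexive sheaf on $X$.*

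*Proof.* A multiple of the divisor is a hyperplane section, and $X^h$ depends only on its support. Apply Theorem 4.5.1 with $V$ a hyperplane. ∎

**Corollary 4.5.4** (Cohomology comparison). *In Theorem 4.5.1, suppose that $X$ is smooth. Then $\operatorname{Pic}(X)\simeq\operatorname{Pic}(X^h)$. For every vector bundle $\mathcal F$ on $X$, the map $\mathrm H^j(X,\mathcal F)\to\mathrm H^j(X^h,\mathcal F^h)$ is an isomorphism for $j=0,1$. These statements hold for both the Zariski and the h-étale topology.*

*Proof.* Reflexive sheaves of rank one on $X$ are invertible, which gives the first statement. Full faithfulness gives the case $j=0$. Interpreting $\mathrm H^1$ by extensions of the structure sheaf, it also gives injectivity for $j=1$.

An h-étale extension of $\mathcal O^h$ by $\mathcal F^h$ is locally free. By Theorem 4.5.1 it comes from a complex $\mathcal F\to\mathcal E\to\mathcal O_X$. This complex is short exact on an open neighborhood $U$ of $Z$. The complement of $U$ has codimension at least $3$, so $\mathrm H^1(U,\mathcal F)=\mathrm H^1(X,\mathcal F)$. This proves surjectivity. The Zariski case follows because Zariski $\mathrm H^1$ injects into h-étale $\mathrm H^1$. ∎

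### 4.6 Failures of algebraizability

We end by showing that the hypotheses of the two existence theorems are needed.

**Corollary 4.6.1** (Tubular neighborhoods in projective space). *Let $V\subset\mathbf P^N_{\mathbf C}$ be a smooth connected closed subvariety with $0<\dim V<N$. Every vector bundle on the Henselization of $\mathbf P^N$ along $V$ is algebraizable if and only if $\dim V\ge2$ and $V$ is admissible.*

*Proof.* Sufficiency is Theorem 4.5.1 for $X=\mathbf P^N$. In each remaining case we construct a non-algebraizable bundle which is Zariski locally trivial. An algebraization of a vector bundle can be replaced by its double dual. In particular, the algebraizable line bundles are the $\mathcal O(m)^h$ with $m\in\mathbf Z$.

(a) Suppose that $V$ is a curve, with infinitesimal neighborhoods $V_n$. Its conormal bundle has negative degree, so Riemann–Roch gives $\chi(\mathcal O_{V_n})\to-\infty$. Hence $\mathrm H^1(V_n,\mathcal O)\ne0$ for large $n$, and $\operatorname{Pic}(V_n)$ is then uncountable. Every line bundle on $V_n$ lifts to $X^h$, since Zariski $\mathrm H^2$ vanishes on a curve. So $X^h$ has uncountably many line bundles, and they are not all algebraizable.

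(b) Suppose that $\dim V\ge2$ and that $q:V'\to V$ is a nontrivial connected finite étale cover. Put $\mathcal A=q_*q^{-1}\mathcal O^h$. Over each affine open $\operatorname{Sph}(B)$ of $X^h$, the cover lifts to $\operatorname{Spec}(B)$ by Theorem 2.3. So $\mathcal A$ is Zariski locally free.

Suppose $\mathcal A=\mathcal E^h$ with $\mathcal E$ reflexive. By Lemma 4.5.2(2), the unit and the multiplication $\mathcal A\to\mathcal Hom(\mathcal A,\mathcal A)$ algebraize. They make $\mathcal E$ a finite étale algebra on a Zariski neighborhood of $V$, restricting to $q_*\mathcal O_{V'}$ on $V$. This neighborhood is simply connected, because its complement in $\mathbf P^N$ has codimension at least $2$. Thus $q$ splits, a contradiction.

(c) Suppose that $\mathcal O_V(1)$ is an $\ell$-th power for a prime $\ell$. Then its class in $\mathrm H^2_{\text{ét}}(V,\mu_\ell)$ vanishes. The Kummer sequence for $(\mathcal O^h)^\times$ gives a line bundle $\mathcal L$ on $X^h$ with $\mathcal L^{\otimes\ell}\simeq\mathcal O(1)^h$.

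On an affine open $\operatorname{Sph}(B)$ where $\mathcal O(1)^h$ is trivial, $\mathcal L$ is induced by a $\mu_\ell$-torsor. That torsor lifts to $\operatorname{Spec}(B)$, so $\mathcal L$ is Zariski locally trivial. Comparing degrees on a curve in $V$ shows that $\mathcal L$ is not of the form $\mathcal O(m)^h$. ∎

**Example 4.6.2.** Let $A$ be a Henselian discrete valuation ring of any characteristic, with uniformizer $t$. Let $X\subset\mathbf P^2_A$ be the cubic
$$xyz+t(x^3+y^3+z^3)=0 .$$
It is flat, with smooth generic fiber and reduced special fiber, so it is normal. The special fiber $Z$ is a triangle.

For $\lambda\in A^\times$, let $\mathbb V_\lambda$ be the Zariski local system of free rank one $A$-modules with monodromy $\lambda$ around the triangle. Put $\mathcal G_\lambda=\mathbb V_\lambda\otimes_A\mathcal O^h$. At the generic point $\eta$, the local system $\mathbb L_\eta(\mathcal G_\lambda)$ descends to the normal model $X$, with monodromy group $\lambda^{\mathbf Z}$. By Theorem 3.4.2 and Proposition 3.4.3, the line bundle $\mathcal G_\lambda$ is algebraizable exactly when $\lambda$ is a root of unity.

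For example, $\mathcal G_{1+t}$ is not algebraizable over $\mathbf F_p[[t]]$ or $\mathbf C[[t]]$. Its formal completion is algebraizable, by Grothendieck's theorem.

The same argument applies to the Henselized coordinate ring of an affine open containing the three nodes. So even in characteristic $p$, a coherent sheaf on an affine Henselian scheme need not come from a module. This contradicts Theorem 3.2.8 in an arXiv version of [De1], a statement which we have not used. ∎

## Appendix: Limits

We record the limit argument used to pass between $\Delta_x$ and the finite models.

**Lemma A.1.** *Let $x$ be a point of a Noetherian scheme $X$, and let $Y$ range over the finite models at $x$.*

1. *If every $Y_Z$ is connected, then $\Delta_x$ is connected.*
2. *Every local system on $\Delta_x$ is the pullback of a Zariski local system on some $Y_Z$.*
3. *An isomorphism between the pullbacks to $\Delta_x$ of two Zariski local systems on $Y_Z$ is defined on $Y'_Z$ for some finite model $Y'\to Y$.*

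*Proof.* The integral quasi-coherent algebra $\nu_*\mathcal O_{X_x^+}$ is the filtered union of its finite subalgebras. Hence $X_x^+=\varprojlim Y$ and $\Delta_x=\varprojlim Y_Z$, with surjective projections. Every quasi-compact open subset of $\Delta_x$ is the preimage of an open subset of some $Y_Z$ [EGA, IV, §8.2]. By surjectivity, finite covers and finite partitions by such opens descend too. This proves (1).

On a quasi-compact open, a map between constant sheaves of finitely generated modules is given by a finite open partition and one module map on each piece. A local system is therefore described by finitely many quasi-compact opens and finitely many module maps, and so is an isomorphism of local systems. These data descend to some $Y_Z$. The cocycle and compatibility conditions hold there because $\Delta_x\to Y_Z$ is surjective. This proves (2) and (3). ∎

## References

[BG] E. Breuillard and T. Gelander, *A topological Tits alternative*, Ann. of Math. 166 (2007).

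[BGH] C. Barwick, S. Glasman and P. Haine, *Exodromy*, arXiv:1807.03281.

[Cor] K. Corlette, *Flat $G$-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[Cox] D. Cox, *Algebraic tubular neighborhoods I*, Math. Scand. 42 (1978).

[De1] S. Devadas, *Henselian schemes in positive characteristic*, J. Algebra 693 (2026); arXiv:2212.08644.

[De2] S. Devadas, *GAGA for Henselian schemes*, J. Inst. Math. Jussieu (2025); arXiv:2306.01722.

[dJ1] A. J. de Jong, *No Theorem B for henselian affine schemes*, Stacks Project Blog, November 2018.

[dJ2] A. J. de Jong, *Coh proper henselian schemes*, Stacks Project Blog, February 2019.

[EGA] A. Grothendieck and J. Dieudonné, *Éléments de géométrie algébrique*, Publ. Math. IHÉS, 1960–1967.

[Ey] P. Eyssidieux, *Sur la convexité holomorphe des revêtements linéaires réductifs d'une variété projective algébrique complexe*, Invent. Math. 156 (2004).

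[Fa] G. Faltings, *Algebraisation of some formal vector bundles*, Ann. of Math. 110 (1979).

[FL] W. Fulton and R. Lazarsfeld, *Connectivity and its applications in algebraic geometry*, in Lecture Notes in Math. 862, Springer, 1981.

[Ga] O. Gabber, *Affine analog of the proper base change theorem*, Israel J. Math. 87 (1994).

[GKU] Y. Gongyo, F. Kato and T. Uchiba, *Non-vanishing of the structure-sheaf cohomology of affine henselian schemes and henselian affinoids*, arXiv:2609.30851.

[GM] M. Goresky and R. MacPherson, *Stratified Morse Theory*, Springer, 1988.

[GS] M. Gromov and R. Schoen, *Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[Hu] J. Hubbard, *On the cohomology of Nash sheaves*, Topology 11 (1972).

[Ka] F. Kato, *On Henselian rigid geometry*, Taiwanese J. Math. 21 (2017).

[LR] B. Lasell and M. Ramachandran, *Observations on harmonic maps and singular varieties*, Ann. Sci. École Norm. Sup. 29 (1996).

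[No] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

[Sa] J. H. Sampson, *Applications of harmonic maps to Kähler geometry*, Contemp. Math. 49 (1986).

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.

[SGA4] M. Artin, A. Grothendieck and J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*, Lecture Notes in Math. 269, 270, 305, Springer.

[SP] The Stacks Project Authors, *The Stacks Project*.

[Ve] J.-L. Verdier, *Stratifications de Whitney et théorème de Bertini–Sard*, Invent. Math. 36 (1976).

[Zu] K. Zuo, *Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact Kähler manifolds*, J. Reine Angew. Math. 472 (1996).
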